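\documentclass[twoside]{amsart}
\usepackage{amssymb,amsmath,amsopn}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\newtheorem*{ques}{Question}
\newtheorem{prob}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}

\begin{document}
\title[Non-additive discrepancy and Borsuk numbers]{On non-additive discrepancy and the multiple Borsuk numbers of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Spencer's discrepancy theorem does not need additivity. Given $m$ set functions, each changing by at most one when an element is added, the ground set can be split into two parts on which the values of each function differ by $O(\sqrt m)$. This is optimal, and improves the earlier bound $O(\sqrt{m\log m})$. The same holds for any fixed number of parts, whether or not it is a prime power. As consequences, we find that the least number of sets of Hamming diameter at most $n-s$ that cover the $n$-cube is of order $s^2$ for $s\le\sqrt n$, and we obtain the corresponding results for generalized Kneser graphs and for consensus division with monotone utilities.
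\end{abstract}

\maketitle

\section{Introduction}

A theorem of Spencer \cite{Sp85} from 1985 states that for any $m$ subsets of a finite set, the elements can be colored red and blue so that in each subset the numbers of red and blue elements differ by $O(\sqrt m)$. The proofs known to us rely on the additivity of counting. The following question asks whether this is necessary. Here and below, $[n]=\{1,\ldots,n\}$.

\begin{ques}
Let $F_1,\ldots,F_m$ be real functions on the subsets of $[n]$, each of which changes by at most one when an element is added to a set. Is there always a set $S$ such that $|F_i(S)-F_i([n]\setminus S)|\le C\sqrt m$ for all $i$, where $C$ is an absolute constant?
\end{ques}

Hollender, Manurangsi, Meka and Suksompong \cite{HMMS} proved the bound $O(\sqrt{m\log m})$, and left open whether the logarithm can be removed. Dupr\'e la Tour and Fujii \cite{DF} obtained $O(\sqrt{m\log(mq)})$ for partitions into $q$ parts, provided that $q$ is a prime power. Both arguments find a fractional partition by a theorem of Borsuk--Ulam type and round it at random, and the logarithm comes from the rounding. We know of no better general bounds.

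The question is also a relative of Borsuk's problem \cite{B33} on dividing a set into parts of smaller diameter. In his survey of this problem, Kalai \cite[Section 4.4]{Ka15} asked how many sets of a given diameter are needed to cover the discrete cube. Balogh, Cherkashin and Kiselev \cite{BCK} studied the same question for the middle layers of the cube, that is, for generalized Kneser graphs. They constructed colorings from Hadamard matrices, and showed that these are optimal up to a constant factor among colorings of a special, linear type.

One of our applications concerns the multiple Borsuk numbers of Hujter and L\'angi \cite{HL}. They showed that a $k$-fold cover of the Euclidean $n$-ball by sets of smaller diameter has at least $2k+n-1$ members, by applying the Borsuk--Ulam Theorem to the distances from the members and counting how many members contain a pair of antipodal points between them. We use the following version of their notion.

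\begin{defn}
For integers $k\ge1$ and $1\le s\le n$, let $b_k(n,s)$ be the least size of a family of sets of Hamming diameter at most $n-s$, repetitions allowed, such that each point of $\{-1,1\}^n$ lies in at least $k$ of them.
\end{defn}

We answer the Question in the affirmative, and deduce that $b_1(n,s)$ is of order $s^2$ for $s\le\sqrt n$. The proof has two ingredients. In Section~\ref{sec:maps} we establish an inequality of Borsuk--Ulam type which produces a vertex of the cube directly, so that no rounding is needed. In Section~\ref{sec:lip} we apply it to a map that records, for every multiplicity $j$, which of the functions stand out above the $(j+1)$st largest one. This yields the main result, Theorem~\ref{thm:main}. Section~\ref{sec:covers} deals with multiple covers and Kneser graphs, and Section~\ref{sec:goods} with the division of indivisible goods. Section~\ref{sec:remarks} contains a remark on the fractional problem and two open questions.

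Throughout the paper $q\ge2$ is an integer, and $X=\Z_q^n$ is equipped with the Hamming distance $\dist$. We put $\tau z=z+(1,\ldots,1)$. If $q=2$, we identify $X$ with $\{-1,1\}^n$, so that $\tau z=-z$. A function $g:X\to\R$ is \emph{$c$-Lipschitz} if $|g(z)-g(z')|\le c\dist(z,z')$ for all $z,z'$. Its \emph{oscillation} at $z$ is
\[
\osc_z g=\max_{B(z)}g-\min_{B(z)}g,\qquad\text{where } B(z)=\{z'\in X:\dist(z,z')\le1\}.
\]
We write $t_+=\max\{t,0\}$.

We record three simple facts. The third is the construction of \cite{BCK}.

\begin{rem}\label{rem:order}
For every $j$, the $j$th largest of finitely many $c$-Lipschitz functions is $c$-Lipschitz.
\end{rem}

\begin{rem}\label{rem:diam}
Every nonempty $A\subseteq\{-1,1\}^n$ satisfies $\diam A=n-\dist(A,-A)$.
\end{rem}

\begin{rem}\label{rem:hadamard}
If $s\le\sqrt n$, then $b_k(n,s)<4ks^2$.
\end{rem}

\begin{proof}
Let $N$ be the power of two with $s^2\le N<2s^2$, let $(\varepsilon_{ij})$ be a Hadamard matrix of order $N$, and put $\ell_i(z)=\sum_{j\le s^2}\varepsilon_{ij}z_j$. Since $\sum_i\ell_i(z)^2=Ns^2$, the $2N$ sets $\{\ell_i\ge s\}$ and $\{\ell_i\le-s\}$ cover the cube. If $z$ and $z'$ lie in the same set, then $|\ell_i(z+z')|\ge2s$, so they agree in at least $s$ coordinates. Now take each set $k$ times.
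\end{proof}

\section{Equivariant maps on Hamming spaces}\label{sec:maps}

The result of this section involves neither $n$ nor $q$ in its bound. It is essential for us that both sides of the inequality are evaluated at the same point.

\begin{thm}\label{thm:BU}
Let $W$ be a finite dimensional Euclidean space, and let $T$ be an orthogonal transformation of $W$ with no nonzero fixed vector. Let $w_1,\ldots,w_M\in W$ have length at most one, and let $g_1,\ldots,g_M:X\to\R$. Assume that $\psi=\sum_\alpha g_\alpha w_\alpha$ satisfies $\psi(\tau z)=T\psi(z)$ for every $z\in X$. Then there is a point $z\in X$ with
\[
|\psi(z)|\le\sum_{\alpha=1}^M\osc_z g_\alpha .
\]
\end{thm}

The proof imitates the deformation of a Dirac operator by a potential, as in Witten's work \cite{W82} and in the proof of Gromov's cube inequality for scalar curvature by Wang, Xie and Yu \cite{WXY}. Our operator is modelled on the periodic free resolution of a cyclic group, and its signs play the same role as in Huang's matrix \cite{Hu19}. Only linear algebra is needed, and no result of these papers is used.

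Let $\Lambda=\bigoplus_j\Lambda^jW$ be the exterior algebra of $W$ with its usual inner product, and let $\hat T$ be the orthogonal transformation of $\Lambda$ induced by $T$. For $w\in W$, let $\gamma(w)$ be the sum of the exterior multiplication by $w$ and its adjoint. Then $\gamma(w)$ is symmetric, depends linearly on $w$, and reverses the parity of the degree. We recall the standard identities
\begin{equation}\label{eq:clifford}
\gamma(w)^2=|w|^2I,\quad \hat T\gamma(w)=\gamma(Tw)\hat T,\quad \sum_j(-1)^j\tr(\hat T|_{\Lambda^jW})=\det(I-T).
\end{equation}

Let $E$ be the Euclidean space of all functions $\phi:X\to\Lambda$, and let $P_j:E\to E$ denote averaging over the $j$th coordinate. The $P_j$ are commuting orthogonal projections. For an integer $t$, set
\[
P_{j,t}=I-P_j\ \text{ if $t$ is even},\qquad P_{j,t}=P_j\ \text{ if $t$ is odd}.
\]
Thus $P_{j,t}+P_{j,t-1}=I$ and $P_{j,t}P_{j,t-1}=0$.

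Let $\HH$ be the algebraic orthogonal direct sum of copies of $E$, one for each $r\in\Z_{\ge0}^n$. We write $[r,\phi]$ for the element $\phi$ in the copy with index $r$, and put $|r|=r_1+\cdots+r_n$. The copies with $|r|=R$ span a finite dimensional subspace $\HH_R$, and $u_R$ denotes the component of $u\in\HH$ in it. We also regard $u$ as a vector valued function on $X$, so that $\|u\|^2=\sum_z|u(z)|^2$, and real functions on $X$ act on $\HH$ by multiplication.

With $e_j$ denoting the $j$th standard basis vector, define
\[
d_j[r,\phi]=(-1)^{r_1+\cdots+r_{j-1}}\sqrt{r_j+1}\;[r+e_j,P_{j,r_j}\phi].
\]
Its adjoint is
\[
d_j^*[r,\phi]=(-1)^{r_1+\cdots+r_{j-1}}\sqrt{r_j}\;[r-e_j,P_{j,r_j-1}\phi],
\]
which is zero if $r_j=0$. Put $d=\sum_jd_j$ and $D=d+d^*$. Note that $d$ maps $\HH_R$ into $\HH_{R+1}$, and that $(du)(z)$ depends only on the values of $u$ on $B(z)$.

We need two lemmas about these operators.

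\begin{lem}\label{lem:square}
The operator $D^2$ maps each $\HH_R$ into itself, and its eigenvalues on $\HH_R$ lie in $[R,R+n]$. The kernel of $D$ consists of the elements $[0,\phi]$ with $\phi$ constant. Furthermore, $\|du\|\le\sqrt{R+n}\,\|u\|$ for every $u\in\HH_R$.
\end{lem}

\begin{proof}
Let $D_j=d_j+d_j^*$. If $i<j$, then $D_i$ changes $r_i$ by one, and thereby reverses the sign in the definition of $D_j$. Apart from this, neither operator affects the sign, coefficient or projection used by the other. Hence $D_iD_j=-D_jD_i$. Since $d_j^2=0$, we have
\[
D_j^2[r,\phi]=\big[r,\big((r_j+1)P_{j,r_j}+r_jP_{j,r_j-1}\big)\phi\big]=\big[r,(r_jI+P_{j,r_j})\phi\big].
\]
Consequently,
\[
D^2[r,\phi]=\Big[r,\Big(|r|I+\sum_{j=1}^nP_{j,r_j}\Big)\phi\Big],
\]
which gives the bounds on the eigenvalues. It also shows that $\ker D=\ker D^2$ consists of the elements $[0,\phi]$ with $P_j\phi=\phi$ for all $j$, that is, with $\phi$ constant. Finally, if $u\in\HH_R$, then $du$ and $d^*u$ are orthogonal, and so $\|du\|^2\le\|Du\|^2\le(R+n)\|u\|^2$.
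\end{proof}

\begin{lem}\label{lem:comm}
If $g:X\to\R$, $u\in\HH_R$ and $v\in\HH_{R+1}$, then
\[
|\langle v,(gd-dg)u\rangle|\le\frac{\sqrt{R+n}}2\sum_{z\in X}(\osc_zg)\big(|u(z)|^2+|v(z)|^2\big).
\]
\end{lem}

\begin{proof}
For $t\in\R$, let $\chi_t$ be the indicator function of $\{g>t\}$. Let $\chi_t^+$ be the indicator of those points of $\{g>t\}$ that have a neighbor in $\{g\le t\}$, and $\chi_t^-$ that of those points of $\{g\le t\}$ that have a neighbor in $\{g>t\}$. As $(du)(z)$ depends only on the values of $u$ on $B(z)$, we have
\[
\chi_td-d\chi_t=\chi_td(1-\chi_t)-(1-\chi_t)d\chi_t=\chi_t^+d\chi_t^--\chi_t^-d\chi_t^+ .
\]
Multiplication by a function preserves $\HH_R$. Thus, by Lemma~\ref{lem:square},
\begin{align*}
|\langle v,(\chi_td-d\chi_t)u\rangle|&\le\sqrt{R+n}\,\big(\|\chi_t^+v\|\,\|\chi_t^-u\|+\|\chi_t^-v\|\,\|\chi_t^+u\|\big)\\
&\le\frac{\sqrt{R+n}}2\sum_z\big(\chi_t^+(z)+\chi_t^-(z)\big)\big(|u(z)|^2+|v(z)|^2\big).
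\end{align*}
Here $\chi_t^+(z)+\chi_t^-(z)$ equals one if $\min_{B(z)}g\le t<\max_{B(z)}g$, and zero otherwise. Since $g=\min g+\int_{\min g}^{\max g}\chi_t\,\mathrm dt$, the assertion follows by integration.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BU}]
Put $\omega(z)=\sum_\alpha\osc_zg_\alpha$, and suppose that $|\psi(z)|>\omega(z)$ for every $z$. As $X$ is finite, we may choose $\lambda>0$ such that
\[
\lambda^2\big(|\psi(z)|^2-\omega(z)^2\big)\ge n+1\qquad\text{for every }z\in X.
\]
Define $V[r,\phi]=(-1)^{|r|}\lambda\,[r,\gamma(\psi)\phi]$, where $\gamma(\psi)\phi$ is the function $z\mapsto\gamma(\psi(z))\phi(z)$. The operator $V$ is symmetric and preserves each $\HH_R$, and by \eqref{eq:clifford},
\[
\|Vu\|^2=\lambda^2\sum_z|\psi(z)|^2|u(z)|^2 .
\]

\emph{Step 1}. We show that $\|(D+V)u\|\ge\|u\|$ for every $u\in\HH$.

We have $\langle Du,Vu\rangle=\langle u,(Vd+dV)u\rangle$. Each $\gamma(w_\alpha)$ commutes with $d$, and so on $\HH_R$,
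\[
Vd+dV=(-1)^{R+1}\lambda\sum_\alpha(g_\alpha d-dg_\alpha)\gamma(w_\alpha).
\]
Apply Lemma~\ref{lem:comm} to $g_\alpha$ and the vectors $\gamma(w_\alpha)u_R$ and $u_{R+1}$. Since $|\gamma(w_\alpha)u_R(z)|\le|u_R(z)|$, summing over $\alpha$ and $R$ gives
\begin{align*}
2|\langle Du,Vu\rangle|&\le\lambda\sum_{R,z}\sqrt{R+n}\;\omega(z)\big(|u_R(z)|^2+|u_{R+1}(z)|^2\big)\\
&\le2\lambda\sum_{R,z}\sqrt{R+n}\;\omega(z)|u_R(z)|^2\\
&\le\sum_{R,z}\big(R+n+\lambda^2\omega(z)^2\big)|u_R(z)|^2 .
\end{align*}
By Lemma~\ref{lem:square}, $\|Du\|^2\ge\sum_RR\|u_R\|^2$. Therefore
\[
\|(D+V)u\|^2\ge\sum_{R,z}\big(\lambda^2|\psi(z)|^2-\lambda^2\omega(z)^2-n\big)|u_R(z)|^2\ge\|u\|^2 .
\]

\emph{Step 2}. We find a unit vector $u\in\HH$ with $\|(D+V)u\|<1$.

If $\phi$ takes its values in $\Lambda^jW$, call $[r,\phi]$ even or odd according to the parity of $|r|+j$. This splits $\HH$ into two orthogonal subspaces, which are interchanged by both $D$ and $V$. The orthogonal operator
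\[
U[r,\phi]=[r,\hat T\circ\phi\circ\tau^{-1}]
\]
preserves them. It commutes with $D$, because $\tau$ permutes the values of each coordinate separately. It commutes with $V$ by \eqref{eq:clifford} and the relation $\psi(\tau z)=T\psi(z)$.

If $F$ is a finite dimensional $U$-invariant subspace which is the sum of its even and odd parts, put
\[
\str F=\tr(U|_{F^{\mathrm{even}}})-\tr(U|_{F^{\mathrm{odd}}}).
\]
Observe that $\str F=0$ whenever some invertible operator on $F$ commutes with $U$ and interchanges the two parts.

Let $N>n$ be an integer, and let $F_N$ be the sum of the eigenspaces of $D^2$ with eigenvalue at most $N$. By Lemma~\ref{lem:square}, $F_N$ is finite dimensional and contains $\HH_R$ for every $R\le N-n$. Since $D$ is invertible on each eigenspace with a positive eigenvalue, our observation and \eqref{eq:clifford} give
\[
\str F_N=\str\ker D=\det(I-T)\ne0 .
\]
Let $\Pi$ be the orthogonal projection onto $F_N$. The restriction of $\Pi(D+V)$ to $F_N$ commutes with $U$ and interchanges the even and odd parts, and hence it is not invertible. As $F_N$ is invariant under $D$, there is a unit vector $u\in F_N$ with $Du=-\Pi Vu$.

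Put $K=\lambda\max|\psi|$ and $u'=\sum_{R>N-n}u_R$. Then $(N-n)\|u'\|^2\le\|Du\|^2\le K^2$. Furthermore, $V(u-u')\in F_N$, and so
\[
\|(D+V)u\|=\|(I-\Pi)Vu\|=\|(I-\Pi)Vu'\|\le\frac{K^2}{\sqrt{N-n}} .
\]
For large $N$ this is less than one, which contradicts Step 1.
\end{proof}

\section{Lipschitz functions and set functions}\label{sec:lip}

We are ready to state the main result.

\begin{thm}\label{thm:main}
For any $1$-Lipschitz functions $f_1,\ldots,f_m:\Z_q^n\to\R$ there is a point $z$ such that
\[
|f_i(\tau^az)-f_i(\tau^{a'}z)|\le100\sqrt{qm}\qquad\text{for all }i\in[m]\text{ and }a,a'\in\Z_q .
\]
\end{thm}

We derive it from a statement that does not involve the number of functions. Let $\mu_i(z)$ be the median of the $q$ numbers $f_i(\tau^az)$; for even $q$ this means the average of the two middle ones. Put
\[
y_{i,a}(z)=f_i(\tau^az)-\mu_i(z).
\]
Let $h_j(z)$ be the $j$th largest of the $qm$ numbers $|y_{i,a}(z)|$, and let $h_j=0$ for $j>qm$. By Remark~\ref{rem:order}, the functions $y_{i,a}$ and $h_j$ are $2$-Lipschitz. They satisfy $y_{i,a}(\tau z)=y_{i,a+1}(z)$ and $h_j(\tau z)=h_j(z)$.

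\begin{lem}\label{lem:mult}
For every integer $p\ge1$ there is a point $z$ with $h_1(z)-h_{p+1}(z)\le50\sqrt p$.
\end{lem}

\begin{proof}
Adding zero functions to the list $f_1,\ldots,f_m$ does not change any $h_j$, so we may assume that $qm\ge p$. We write $\alpha$ for a pair $(i,a)$. Put
\[
\kappa_j=j^{-2/3}\ \ (j\in[p]),\qquad\kappa_{p+1}=0,\qquad\beta_j=\kappa_j-\kappa_{j+1}>0\ \ (j\in[p]),
\]
and define
\[
g_\alpha^{(j)}=\sgn(y_\alpha)\big(|y_\alpha|-h_{j+1}-4\big)_+,\qquad g_\alpha=\sum_{j=1}^p\beta_jg_\alpha^{(j)} .
\]

First we estimate the oscillations. For $t\ge0$, the expression $\sgn(y)(|y|-t)_+$ is $1$-Lipschitz in each of $y$ and $t$. Hence $g_\alpha^{(j)}$ is $4$-Lipschitz, and $\osc_zg_\alpha^{(j)}\le8$. If $g_\alpha^{(j)}$ is nonzero at some point of $B(z)$, then $|y_\alpha(z)|>h_{j+1}(z)$, because $|y_\alpha|-h_{j+1}$ is $4$-Lipschitz. This happens for at most $j$ indices $\alpha$. Thus, for every $z$,
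\begin{equation}\label{eq:osc}
\sum_\alpha\osc_zg_\alpha\le8\sum_{j=1}^pj\beta_j=8\sum_{j=1}^p\kappa_j\le24p^{1/3}.
\end{equation}

Let $W$ be the space of the real arrays $(x_{i,a})$ with $\sum_ax_{i,a}=0$ for all $i$, and let $(Tx)_{i,a}=x_{i,a+1}$. Then $T$ has no nonzero fixed vector in $W$. Let $w_\alpha$ be the orthogonal projection of the $\alpha$th standard basis vector onto $W$. The map $\psi=\sum_\alpha g_\alpha w_\alpha$ is the projection of the array $g=(g_\alpha)$, and it satisfies $\psi(\tau z)=T\psi(z)$.

By the choice of $\mu_i$, for each $i$ at most $q/2$ of the numbers $g_{i,a}(z)$ are positive, and at most $q/2$ are negative. Their sum is not larger in absolute value than the sum of the positive terms or that of the negative terms, whichever is larger. The Cauchy--Schwarz inequality therefore gives $(\sum_ag_{i,a})^2\le\frac q2\sum_ag_{i,a}^2$, and so
\[
|\psi|^2=\sum_i\Big(\sum_ag_{i,a}^2-\frac1q\Big(\sum_ag_{i,a}\Big)^2\Big)\ge\frac12|g|^2 .
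\]
By Theorem~\ref{thm:BU} and \eqref{eq:osc}, there is a point $z$ with
\begin{equation}\label{eq:g}
|g(z)|\le24\sqrt2\,p^{1/3}.
\end{equation}
From now on all functions are evaluated at this point.

Choose distinct indices $\alpha_1,\ldots,\alpha_p$ with $|y_{\alpha_l}|=h_l$, and put $\delta_r=h_r-h_{r+1}$. For $l\in[p]$ we have
\[
|g_{\alpha_l}|\ge\sum_{j=l}^p\beta_j(h_l-h_{j+1}-4)=\sum_{r=l}^p\kappa_r\delta_r-4\kappa_l .
\]
Let $v_l=l^{2/3}-(l-1)^{2/3}$. Then $\sum_{l\le r}v_l=1/\kappa_r$ and $0<v_l\le l^{-1/3}$. Multiplying the last inequality by $v_l$ and summing over $l$, we obtain
\[
\sum_{l=1}^pv_l|g_{\alpha_l}|\ge\sum_{r=1}^p\delta_r-4\sum_{l=1}^p\frac1l\ge h_1-h_{p+1}-8\sqrt p .
\]
On the other hand, since $v_l=\int_{l-1}^l\frac23x^{-1/3}\,\mathrm dx$, we have
\[
\sum_{l=1}^pv_l^2\le\int_0^p\frac49x^{-2/3}\,\mathrm dx=\frac43p^{1/3}.
\]
Together with \eqref{eq:g}, this yields $\sum_lv_l|g_{\alpha_l}|\le16\sqrt6\,\sqrt p<40\sqrt p$, and the assertion follows.
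\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:mult} with $p=qm$. As $h_{p+1}=0$, at the resulting point $z$ every $f_i(\tau^az)$ is within $50\sqrt{qm}$ of $\mu_i(z)$.
\end{proof}

For $z\in X$ and $a\in\Z_q$, put $S_a(z)=\{j\in[n]:z_j=a\}$. These sets form a partition of $[n]$, possibly with empty parts, and $S_a(z)=S_0(\tau^{-a}z)$. Applying Theorem~\ref{thm:main} to the functions $f_i(z)=F_i(S_0(z))$ gives the following, whose case $q=2$ answers the Question.

\begin{cor}\label{cor:disc}
Let $F_1,\ldots,F_m$ be real functions on the subsets of $[n]$, each of which changes by at most one when an element is added. For every $q\ge2$ there is a partition of $[n]$ into sets $S_a$, $a\in\Z_q$, such that $|F_i(S_a)-F_i(S_{a'})|\le100\sqrt{qm}$ for all $i$, $a$ and $a'$.
\end{cor}

No arithmetic condition on $q$ arises, because the obstruction in the proof of Theorem~\ref{thm:BU} is a nonzero real number, here $\det(I-T)=q^m$.

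\begin{rem}\label{rem:sharp}
Theorem~\ref{thm:main} is optimal in both $q$ and $m$, up to the value of the constant.
\end{rem}

\begin{proof}
It suffices to consider the case that $m$ is a power of two. Let $(\varepsilon_{ij})$ be a Hadamard matrix of order $m$, let $\zeta$ be a primitive $q$th root of unity, and put $L=\lfloor q/2\rfloor$ and $n=Lm$. Index the coordinates by the pairs $(l,j)\in[L]\times[m]$, and set
\[
c_{i,l}(z)=\sum_{j=1}^m\varepsilon_{ij}\zeta^{\,lz_{l,j}},\qquad f_i(z)=\frac12\sum_{l=1}^L\operatorname{Re}c_{i,l}(z).
\]
Each $f_i$ is $1$-Lipschitz, and $f_i(\tau^az)=\frac12\sum_l\operatorname{Re}(\zeta^{al}c_{i,l}(z))$. As functions of $a\in\Z_q$, the terms $\operatorname{Re}(\zeta^{al}c_{i,l}(z))$ have mean zero, are pairwise orthogonal, and have mean square at least $|c_{i,l}(z)|^2/2$. Since $\sum_i|c_{i,l}(z)|^2=m^2$, for every $z$ there is an $i$ such that $a\mapsto f_i(\tau^az)$ has mean zero and mean square at least $Lm/8\ge qm/24$. Two of its values then differ by at least $\sqrt{qm/24}$.
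\end{proof}

For $q=2$ these functions are linear on $\{-1,1\}^n$, so the bound $O(\sqrt m)$ in the Question cannot be improved either.

\section{Multiple covers of the cube and generalized Kneser graphs}\label{sec:covers}

In this section $q=2$. With Theorem~\ref{thm:main} in place of the Borsuk--Ulam Theorem, the counting argument of \cite{HL} carries over to the cube.

\begin{thm}\label{thm:cover}
For all $k\ge1$ and $1\le s\le n$, we have
\[
b_k(n,s)\ge2k-1+\frac{s^2}{20000}.
\]
In particular, $s^2/20000<b_1(n,s)<4s^2$ whenever $s\le\sqrt n$.
\end{thm}

\begin{proof}
Let $A_1,\ldots,A_m$ be nonempty sets of diameter at most $n-s$ that cover the cube $k$-fold. None of them contains two antipodal points. Hence, for every $z$, at least $2k$ of them contain $z$ or $-z$. In particular, $m'=m-2k+1$ is positive.

Apply Theorem~\ref{thm:main} to the functions $f_i=\dist(\cdot,A_i)$ with $i\le m'$, and let $z$ be the resulting point. Only $2k-1$ sets were left out, so $z$ or $-z$ belongs to $A_i$ for some $i\le m'$. Then one of $f_i(z)$ and $f_i(-z)$ is zero, and by Remark~\ref{rem:diam} the other is at least $s$. Thus $s\le100\sqrt{2m'}$, as claimed. The upper bound is Remark~\ref{rem:hadamard}.
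\end{proof}

Equivalently, for $4\le m\le n$, the least possible value of the largest Hamming diameter in a partition of the cube into $m$ parts is $n-\Theta(\sqrt m)$. This determines the order of magnitude in Kalai's question in this range.

The same number of sets must already appear in one small ball, however many sets are used altogether.

\begin{thm}
If $\{-1,1\}^n$ is covered by sets of diameter at most $n-s$, where $1\le s\le n$, then some open ball of radius $s/2$ meets at least $(s/400)^2$ of them.
\end{thm}

\begin{proof}
Let the nonempty sets be $A_1,\ldots,A_m$, and let $\nu$ be the largest number of them that meet an open ball of radius $s/2$. Put $f_i=(s/2-\dist(\cdot,A_i))_+$. By Remark~\ref{rem:diam}, $f_i(z)$ and $f_i(-z)$ are never both positive. In the notation of Lemma~\ref{lem:mult}, this gives
\[
|y_{i,0}(z)|=|y_{i,1}(z)|=\tfrac12\max\{f_i(z),f_i(-z)\}.
\]
Hence $h_1=s/4$ and $h_{4\nu+1}=0$ at every point, and the lemma yields $s/4\le50\sqrt{4\nu}$.
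\end{proof}

Now let $n$ be even. The vertices of the \emph{generalized Kneser graph} $K(n,n/2,s)$ are the $(n/2)$-element subsets of $[n]$, and two of them are adjacent if they have fewer than $s$ elements in common. The next theorem shows that the colorings of these graphs in \cite{BCK} are optimal up to a constant factor among all colorings.

\begin{thm}
If $1\le s\le n/2$, then $\chi(K(n,n/2,s))\ge s^2/20000-1$. Consequently, $\chi(K(n,n/2,s))=\Theta(s^2)$ for $s\le\sqrt n/2$.
\end{thm}

\begin{proof}
Identify the vertices with the points of the middle layer of the cube. Two sets with $t$ common elements correspond to points that agree in exactly $2t$ coordinates. Thus a family of vertices is independent if and only if its diameter is at most $n-2s$. For $s\le\sqrt n/2$, Remark~\ref{rem:hadamard} now gives a proper coloring with fewer than $16s^2$ colors.

Conversely, let $A_1,\ldots,A_m$ be the nonempty classes of a proper coloring. Let $f_i=\dist(\cdot,A_i)$ for $i\in[m]$, and let $f_0(z)$ be the number of positive coordinates of $z$. Put $\theta=100\sqrt{2(m+1)}$. By Theorem~\ref{thm:main}, there is a point $z$ with $|f_i(z)-f_i(-z)|\le\theta$ for $0\le i\le m$. The case $i=0$ shows that some point $z'$ of the middle layer is within distance $\theta/2$ of $z$. If $z'\in A_i$, then
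\[
2s\le f_i(-z')-f_i(z')\le f_i(-z)-f_i(z)+\theta\le2\theta ,
\]
which is the required inequality.
\end{proof}

\section{Consensus division of indivisible goods}\label{sec:goods}

Suppose that each of $m$ agents has a \emph{monotone utility} $u_i$ on the subsets of $[n]$; that is, $u_i(S)\le u_i(S')$ whenever $S\subseteq S'$. No Lipschitz condition is assumed. For an integer $t\ge0$, put
\[
u_i^t(S)=\min\{u_i(S\setminus G):|G|\le t\}.
\]
A partition of $[n]$ into sets $S_a$, $a\in\Z_q$, is a \emph{consensus division up to $t$ goods} if $u_i^t(S_a)\le u_i(S_{a'})$ for all $i$, $a$ and $a'$.

For additive utilities and fixed $q$, the least $t$ that can be guaranteed is of order $\sqrt m$, by a result of Manurangsi and Suksompong \cite{MS22}. For monotone utilities and $q=2$, the bound $O(\sqrt{m\log m})$ was proved in \cite{HMMS}. We show that for every fixed $q$ the two cases have the same order.

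\begin{thm}
For any $m$ monotone utilities and any $q\ge2$, there is a consensus division into $q$ parts up to $2\lceil100\sqrt{qm}\,\rceil$ goods.
\end{thm}

\begin{proof}
Put $\rho=\lceil100\sqrt{qm}\,\rceil$. By monotonicity,
\begin{equation}\label{eq:mono}
u_i^{t+\rho}(S)\le u_i^t(S')\qquad\text{whenever }|S\setminus S'|\le\rho .
\end{equation}
Let $A_i$ be the set of the points $z\in X$ with $u_i^{2\rho}(S_0(z))>\min_au_i(S_a(z))$. We have to find an orbit of $\tau$ that avoids every $A_i$. We may disregard the agents for whom $A_i$ is empty.

Fix $i$ and an orbit. The orbit contains a point $z$ with $u_i^\rho(S_0(z))\le u_i^\rho(S_a(z))$ for all $a$. If $\dist(z,z')\le\rho$, then by \eqref{eq:mono}, for every $a$,
\[
u_i^{2\rho}(S_0(z'))\le u_i^\rho(S_0(z))\le u_i^\rho(S_a(z))\le u_i(S_a(z')),
\]
and so $z'\notin A_i$. Hence the function $f_i=\dist(\cdot,A_i)$ exceeds $\rho$ somewhere on every orbit. By Theorem~\ref{thm:main}, there is an orbit on which each $f_i$ varies by at most $\rho$. On this orbit all the $f_i$ are positive.
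\end{proof}

\section{A remark on fractional covers}\label{sec:remarks}

Hujter and L\'angi also introduced the fractional Borsuk number, whose analogue here is $\inf_kb_k(n,s)/k$. Consider the $2^n$ sets $\{z:\langle x,z\rangle\ge s\}$ with $x\in\{-1,1\}^n$. Each has diameter at most $n-s$. If $s\le\sqrt n$, then by the Central Limit Theorem every point lies in at least a fixed positive proportion of them. This leads to the following.

\begin{rem}
For $s\le\sqrt n$, the quantity $\inf_kb_k(n,s)/k$ is bounded by an absolute constant, although $b_1(n,s)$ is of order $s^2$. In particular, Theorem~\ref{thm:cover} cannot be proved by bounding the sizes of the covering sets.
\end{rem}

Two ranges of the parameters are not settled by our results. If $m>n$, then for linear functions on $\{-1,1\}^n$ Spencer's bound improves to $O(\sqrt{n\log(2m/n)})$. For Lipschitz functions, a uniformly random point gives $O(\sqrt{n\log m})$, so the remaining case is that $m/n$ is unbounded but $m=n^{1+o(1)}$.

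\begin{prob}
For $q=2$ and $m\ge n$, does Theorem~\ref{thm:main} hold with the bound $O(\sqrt{n\log(2m/n)})$?
\end{prob}

The examples in Remark~\ref{rem:sharp} do not come from set functions when $q$ is large. In fact, for prime powers $q$ much larger than $\log m$, the bound of \cite{DF} is better than that of Corollary~\ref{cor:disc}.

\begin{prob}
Does Corollary~\ref{cor:disc} hold with the bound $C\sqrt m$, where $C$ is independent of $q$?
\end{prob}

\end{document}
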